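\documentclass{elsarticle}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\vep}{\varepsilon}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\epf}{\hfill$\Box$\medskip}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}

\begin{document}
\begin{frontmatter}
\title{Existence and non-existence of heavy nuclei in Skyrme--Hartree--Fock theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hartree--Fock model of a nucleus with $N$ nucleons, a Skyrme interaction with effective mass and gradient terms, and Coulomb repulsion of strength $\kappa$. For large $N$ we find the sharp threshold in the existence problem of Gogny and Lions: ground states exist when $\kappa N$ stays below a constant $g_*$, and do not exist when it stays above $g_*$. This constant is the fission threshold of a liquid drop whose surface tension is that of the Hartree--Fock model. We also derive the volume, surface and Coulomb terms of the Bethe--Weizs\"acker formula. The results hold when nuclear matter is bound, its Landau parameter $F_0$ is positive, and the gradient coefficient exceeds a constant independent of $N$.
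\end{abstract}
\end{frontmatter}

\section{Introduction}
Since the work of Vautherin and Brink \cite{VB}, the Hartree--Fock (HF) method with Skyrme's effective interaction has been a standard tool for computing masses and shapes of nuclei. A nucleus is bound by its own short-range attraction, against the Pauli principle and the Coulomb repulsion. The model is therefore translation invariant, and one expects ground states only for a limited range of nucleon numbers.

For symmetric nuclei, without spin-orbit and Coulomb exchange terms, the dimensionless energy of $N$ orthonormal orbitals $\phi_i\in H^1(\R^3;\mathbb C^q)$ is
\begin{equation}\label{eq:en}
\cE=\cE_0+\kappa D(\rho),\qquad
\cE_0=\int_{\R^3}\left[(1+\beta\rho)\tau+W(\rho)+\delta|\nabla\rho|^2\right]dx,
\end{equation}
where $\rho=\sum_i|\phi_i|^2$, $\tau=\sum_i|\nabla\phi_i|^2$ and
\[
W(\rho)=-a\rho^2+b\rho^{2+\alpha},\qquad D(\rho)=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .
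\]
Here $q$ is the number of spin-isospin states, $a,b,\alpha,\delta>0$ and $\beta,\kappa\ge0$. We write $E(N)$ for the infimum of \eqref{eq:en} and call a minimizer a ground state.

Uniform nuclear matter of density $r$ has the energy density
\[
e(r)=c_q(1+\beta r)r^{5/3}+W(r),\qquad c_q=\tfrac35(6\pi^2/q)^{2/3}.
\]
Let $\mu=\inf_{r>0}e(r)/r$. The derivative of $e(r)/r$ is strictly convex in $\log r$, so a negative infimum is attained at a unique density $\rho_0$. Put $k_F=(6\pi^2\rho_0/q)^{1/3}$. Our assumptions are
\begin{align}
&\mu<0,\qquad W''(\rho_0)+2\beta k_F^2>0,\tag{A1}\\
&\delta>\max\{\delta_c,\Lambda\beta\}.\tag{A2}
\end{align}
Condition (A1) says that nuclear matter is bound and that its Landau parameter $F_0$ is positive. For $\beta=0$ the second inequality reads $(1+\alpha)(T+3|\mu|)>4T$ with $T=\frac35k_F^2$. It holds at the empirical values $T\approx22$ MeV, $\mu\approx-16$ MeV for all $\alpha\ge1/3$. In (A2), $\delta_c$ is the value of $\delta$ below which some state has a lower energy per particle than uniform matter; it is defined and shown to be finite in section \ref{s:stab}. The constant $\Lambda$, from Theorem \ref{thm:gap}, does not depend on $\delta$.

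The mathematical study of such models goes back to Gogny and Lions \cite{GL}, who reduced existence to a family of strict binding inequalities. As far as we know, these have not been verified for \eqref{eq:en} with many orbitals, even for $\kappa=0$. Translation-invariant HF ground states are known for Newtonian attraction \cite{LL,Lew}, where distant clusters attract each other. Gontier, Lewin and Nazar \cite{GLN} treated the concave energy $\int(\tau-\rho^p/p)$ by a tunnelling argument which needs $p<2$. Neither mechanism applies to \eqref{eq:en}. Moreover, \eqref{eq:en} is not concave in the density matrix, so the usual passage from mixed states to Slater determinants \cite{Lieb,GLN} is unavailable. More is known for models without orbitals. For the Thomas--Fermi--Dirac--von Weizs\"acker functional, non-existence at large mass was proved in \cite{LO,FNV} and convergence to the liquid drop model in \cite{AAB}. The existence threshold of the liquid drop model was recently determined by Chodosh and Gianocca \cite{CG}.

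Here we construct the surface tension $\sigma>0$ of \eqref{eq:en} and prove that, for large $N$, ground states exist if $\kappa N\le g_*-\eta$ and do not exist if $\kappa N\ge g_*+\eta$, where $\eta>0$ is arbitrary and
\begin{equation}\label{eq:gstar}
g_*=\frac{V_*\sigma}{\rho_0},\qquad V_*=5\,\frac{2^{1/3}-1}{1-2^{-2/3}}\approx3.512 .
\end{equation}
For $\kappa N\le g_*$ we obtain the mass formula \cite{Wei}
\begin{equation}\label{eq:BW}
E(N)=\mu N+\sigma\Big(\frac{36\pi}{\rho_0^2}\Big)^{1/3}N^{2/3}
+\frac35\Big(\frac{4\pi\rho_0}{3}\Big)^{1/3}\kappa N^{5/3}+o(N^{2/3}).
\end{equation}
The nuclear parameters are fixed, so no semiclassical approximation is made in the surface layer. Formula \eqref{eq:BW} does not by itself give existence, since it does not detect the loss of a small cluster or of a fraction of one orbital.

In section 2 we use a hidden convexity of \eqref{eq:en} to show that Slater determinants and mixed states have the same minimal energy up to $O(1)$, and we prove coercivity. Section 3 contains the surface tension, the mass formula and the cost of absorbing a small cluster. The existence threshold is proved in section 4, and section 5 summarizes what remains open.

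\section{Basic properties of the energy}
Throughout, $c,C>0$ may depend on the nuclear parameters and on an upper bound for $\kappa N$, but not on $N$. We write $m=1+\beta\rho$.

\subsection{Mixed states and localization}
A \emph{state} is an operator $\gamma=\sum_i|\phi_i\rangle\langle\phi_i|$ on $L^2(\R^3;\mathbb C^q)$ with $0\le\gamma\le1$, $\rho\in L^\infty$ and $\tau\in L^1_{\rm loc}$. It is \emph{finite} if $\rho,\tau\in L^1$. It is \emph{admissible} if $\rho\le\rho_*$, where $\rho_*$ is the positive zero of $W'$. Note that $\rho_0<\rho_*$, because $e'(\rho_0)=\mu<0$. The densities $\rho_B,\tau_B$ of other operators are defined by linearity. For $B\ge0$ and real $w$,
\begin{equation}\label{eq:loc}
|\nabla\rho_B|^2\le4\rho_B\tau_B,\qquad
\tau_{wBw}=w^2\tau_B+w\nabla w\cdot\nabla\rho_B+\rho_B|\nabla w|^2 .
\end{equation}

Projecting the vector $(\phi_i(x))_i$ onto the ball of radius $\sqrt{\rho_*}$ replaces $\gamma$ by $w\gamma w$ with $0\le w\le1$. This \emph{truncation} does not increase $\rho$, $\tau$, $|\nabla\rho|$ or $W(\rho)$, and it lowers the energy unless $\rho\le\rho_*$. It also applies to unbounded densities. Conversely, take a finite state of rank at most $N$. After a cutoff, it is given by $N$ orthogonal, compactly supported functions with $\|\phi_i\|\le1$. Adding $(1-\|\phi_i\|^2)^{1/2}v_i$, with widely spread unit vectors $v_i$ having distant disjoint supports, gives an orthonormal family of nearly the same energy. Hence
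\begin{equation}\label{eq:rank}
E(N)=\inf\{\cE(\gamma):\gamma\text{ finite},\ \operatorname{rank}\gamma\le N\},
\end{equation}
the infimum can be restricted to admissible states, and ground states are admissible. We may therefore modify $W$ on $(2\rho_*,\infty)$, keeping it increasing, so that $W''$ is bounded.

For real $M\ge0$ let
\[
I(M)=\inf\{\cE(\gamma):\gamma\text{ finite},\ \Tr\gamma\le M\}.
\]
Placing states far apart shows that $I$ is subadditive. If $\rho\le2\rho_*$ and $0\le t\le1$, then
\begin{equation}\label{eq:easy}
\cE(t\gamma)\le\cE(\gamma)+C(1-t)\Tr\gamma,\qquad
\Phi:=\kappa\rho*|x|^{-1}\le C\kappa(\Tr\gamma)^{2/3}.
\end{equation}

\begin{lemma}\label{lem:cut}
Let $\gamma$ be finite and admissible, let $\vartheta:\R^3\to[0,\pi/2]$ satisfy $|\nabla\vartheta|\le2$, and put $\chi=\cos\vartheta$, $\chi'=\sin\vartheta$. Then, with $C$ independent of $\kappa$,
\[
\cE(\chi\gamma\chi)+\cE(\chi'\gamma\chi')+\kappa\iint\frac{(\chi^2\rho)(x)(\chi'^2\rho)(y)}{|x-y|}
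\le\cE(\gamma)+C\int_{\{\chi\chi'>0\}}\rho .
\]
\end{lemma}
\pf The kinetic densities of the two pieces add up to $\tau+\rho|\nabla\vartheta|^2$, and their densities are at most $\rho$. Expanding the squares gives $|\nabla(\chi^2\rho)|^2+|\nabla(\chi'^2\rho)|^2\le|\nabla\rho|^2+4\rho^2|\nabla\vartheta|^2$. Finally, $|W(r)|\le Cr$ on $[0,\rho_*]$. \epf

\subsection{Slater determinants and mixed states}
For a finite state $\gamma$ put
\[
Y=\gamma(1-\gamma),\qquad \cA(\gamma)=\int(\rho_Y\tau_Y+\rho_Y^2)+\kappa D(\rho_Y).
\]
\begin{lemma}\label{lem:round}
There is $C_0$ such that $E(N)\le\cE(\gamma)+C_0\cA(\gamma)/(1+\Tr Y)$ for every finite state with $\Tr\gamma\le N-C_0$.
\end{lemma}
\pf By truncating the spectral sum and using dominated convergence, we may assume that $\gamma$ has finite rank. Its range $\mathfrak K$ consists of bounded $H^1$ functions. For a constant $L$ chosen below, let $\gamma_1$ minimize
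\[
\mathcal F=\cE+L\cA/(1+\Tr Y)
\]
among states on $\mathfrak K$ with trace $\Tr\gamma$. From now on $Y$, $\cA$ and $y=\Tr Y$ refer to $\gamma_1$. If $y=0$, then $\gamma_1$ is a projection and we are done.

Firstly, we bound $y$. Let $B$ be a standard Gaussian vector in the real Hilbert--Schmidt space of Hermitian operators on $\mathfrak K$ with $\Tr YB=0$, and let $Z=\sqrt YB\sqrt Y$. For small $|t|$, $\gamma_1+tZ$ is a competitor. Its operator $Y$ equals $Y+tY'-t^2Z^2$, where $Y'=\sqrt Y(B-\gamma_1B-B\gamma_1)\sqrt Y$. The map $B\mapsto B-\gamma_1B-B\gamma_1$ is a self-adjoint contraction. So for Hermitian $O$, both $\EE(\Tr OZ)^2$ and $\EE(\Tr OY')^2$ are at most $\|\sqrt YO\sqrt Y\|_{\rm HS}^2$. For $X\in\{Z,Y'\}$ this gives
\[
\EE\rho_X^2\le\rho_Y^2,\quad \EE\tau_X^2\le\tau_Y^2,\quad
\EE|\nabla\rho_X|^2\le4\rho_Y\tau_Y,\quad \EE(\Tr X)^2\le y^2 .
\]
Also $\EE Z^2=yY-Y^4/\Tr Y^2$, which lies between $(y-1)Y$ and $yY$.

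Consequently the coefficient of $t^2$ in $\cE(\gamma_1+tZ)$ has mean at most $C_1\cA$. The coefficients $\cA_1,\cA_2$ of $t,t^2$ in $\cA(\gamma_1+tZ)$ satisfy $\EE\cA_1^2\le4\cA^2$ and $\EE\cA_2\le\cA-2(y-1)\cA$. The coefficient of $t^2$ in the quotient $\cA/(1+\Tr Y)$ is
\[
\frac1{1+y}\left[\cA_2-\frac{\cA_1\Tr Y'}{1+y}+\frac{\cA\Tr Z^2}{1+y}+\frac{\cA(\Tr Y')^2}{(1+y)^2}\right],
\]
and its mean is at most $\cA(6-y)/(1+y)$. Minimality yields $0\le C_1+L(6-y)/(1+y)$. With $L=2C_1$ we get $y\le13$.

Secondly, we reduce the rank. We keep the eigenvalues of $\gamma_1$ above $1/2$, of which there are at most $\Tr\gamma+26$. The rest, $\sum\lambda_i|u_i\rangle\langle u_i|$, is at most $2Y$. Assign its indices independently and uniformly to $n$ classes. Split each class into groups with $\sum\lambda_i\le1$, all but one having $\sum\lambda_i>1/2$. There are at most $n+52$ groups. Replace each group by the single orbital $\sum e^{i\theta_j}\sqrt{\lambda_j}u_j$, with independent uniform phases. The result is a random state with mean $\gamma_1$. Two indices share a group with probability at most $1/n$, so the fluctuations of the densities satisfy
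\[
\EE\dot\rho^2\le4\rho_Y^2/n,\qquad \EE\dot\tau^2\le4\tau_Y^2/n,\qquad \EE|\nabla\dot\rho|^2\le16\rho_Y\tau_Y/n .
\]
The mean energy is thus at most $\cE(\gamma_1)+C\cA/n$. For a sufficiently large constant $n$ this is at most $\mathcal F(\gamma_1)\le\mathcal F(\gamma)$, and \eqref{eq:rank} applies. \epf

To control $\cA$ we need regularity of the density, uniformly in $N$. For one orbital and $\beta=\kappa=0$, \eqref{eq:en} is a Gross--Pitaevskii energy with higher order interaction, and the convexity of its gradient terms in $\rho$ was used in \cite{BCR} to prove uniqueness. The term $\rho\tau$ destroys this convexity. We recover it, up to a controlled error, in the variable $\sqrt m\,\gamma\sqrt m$.

\begin{theorem}\label{thm:gap}(Bounded gap)
There is $\Lambda\ge1$, depending only on $\beta\rho_*$, such that for $\delta>\Lambda\beta$ and bounded $\kappa N$,
\[
I(N)\le E(N)\le I(N)+C .
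\]
\end{theorem}
\pf We may assume $M=N-C_0\ge1$. By \eqref{eq:easy}, $I(M)\le I(N)+C$. For $0<\vep<1$ let $\gamma$ minimize $\cE^\vep=\cE+\vep\int\langle x\rangle\rho$ among finite states of trace at most $M$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. An admissible minimizer exists, because truncated minimizing sequences are compact in trace norm and the energy is lower semicontinuous. We prove
\begin{equation}\label{eq:tY}
\int\tau_Y\le C\Tr Y
\end{equation}
uniformly in $\vep$. Then $\cA(\gamma)\le C\Tr Y$ by \eqref{eq:easy}, and Lemma \ref{lem:round} gives the theorem as $\vep\to0$.

(i) \emph{Local bounds.} Compare $\gamma$ with $w\gamma w$, where $w^2=1-t\xi^2$, $\xi\in C_c^\infty$ and $t\downarrow0$:
\[
\int\xi^2\left[(1+2\beta\rho)\tau+2\delta|\nabla\rho|^2+\rho(W'(\rho)+\Phi+\vep\langle x\rangle)\right]
\le-\int(m+4\delta\rho)\xi\nabla\xi\cdot\nabla\rho .
\]
By \eqref{eq:loc} and Young's inequality,
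\begin{equation}\label{eq:kato}
\int\xi^2\left(\tfrac12\tau+\delta|\nabla\rho|^2+\vep\langle x\rangle\rho\right)
\le\int(2m\rho+4\delta\rho^2)|\nabla\xi|^2+C\int\rho\xi^2 .
\end{equation}
This extends to $\xi\in H^1$. Applying it on two concentric balls gives, for every $z\in\R^3$,
\begin{equation}\label{eq:locb}
(1+\vep\langle z\rangle)\int_{B_2(z)}(\rho+\tau)\le C .
\end{equation}

(ii) \emph{Second derivatives.} Let $\Psi_h$ be the flow of a fixed smooth field supported in $B_2(z)$ and equal to a coordinate vector on $B_1(z)$. Transport $\gamma$ by the unitary $\phi\mapsto(\det\nabla\Psi_h)^{1/2}\phi\circ\Psi_h$ to get $\gamma_h$. After a change of variables, \eqref{eq:easy} and \eqref{eq:locb} show that $h\mapsto\cE^\vep(\gamma_h)$ has a uniformly bounded second derivative near $0$. It is minimal at $0$, so
\begin{equation}\label{eq:h2}
\cE^\vep(\gamma_h)\le\cE^\vep(\gamma)+Ch^2,\qquad (1+\vep\langle z\rangle)\|\rho_h-\rho\|_2^2\le Ch^2,
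\end{equation}
where the second bound follows from \eqref{eq:loc} and \eqref{eq:locb}.

The operator $\Gamma=\sqrt m\,\gamma\sqrt m$ satisfies $0\le\Gamma\le m$ and
\[
\rho_\Gamma=\rho+\beta\rho^2,\qquad m\tau=\tau_\Gamma-f,\qquad
f=\beta\Big(\frac12+\frac{\beta\rho}{4m}\Big)|\nabla\rho|^2 .
\]
Let $\bar\Gamma=(\Gamma+\Gamma_h)/2$ and define $\bar\rho\ge0$ by $\bar\rho+\beta\bar\rho^2=\rho_{\bar\Gamma}$. Then
\[
0\le\bar\rho-\tfrac12(\rho+\rho_h)\le C(\rho_h-\rho)^2 .
\]
In particular $\bar\Gamma\le\bar m:=1+\beta\bar\rho$. Thus $\bar\gamma=\bar m^{-1/2}\bar\Gamma\bar m^{-1/2}$ is a state, with density $\bar\rho$ and trace at most $M+Ch^2$. By \eqref{eq:easy}, $\cE^\vep(\bar\gamma)\ge\cE^\vep(\gamma)-Ch^2$.

We compare $\cE^\vep(\bar\gamma)$ with the mean of $\cE^\vep(\gamma)$ and $\cE^\vep(\gamma_h)$. The term $\int\tau_\Gamma$ is linear. By \eqref{eq:h2} and the convexity of $D$, the terms $W$, $\kappa D$ and $\vep\langle x\rangle\rho$ exceed their mean by at most $Ch^2$. Put $s=1+2\beta\rho$, $v=\int_0^\rho(1+2\beta r)^{-1}dr$ and $u=v_h-v$. Since $\bar s^2=(s^2+s_h^2)/2$,
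\[
\frac{|\nabla\rho|^2+|\nabla\rho_h|^2}2-|\nabla\bar\rho|^2=\frac{s^2s_h^2}{2(s^2+s_h^2)}|\nabla u|^2\ge\frac14|\nabla u|^2 .
\]
If $\beta>0$, then $f=\beta G(\beta v)|\nabla v|^2$ with a fixed smooth function $G$. Moreover $\bar v=v+\omega(u)$ with $\omega(u)=(4\beta)^{-1}\log\frac12(1+e^{4\beta u})$, so $\omega(0)=0$, $\omega'(0)=\frac12$ and $|\omega''|\le\beta$. Taylor's formula gives
\[
\left|\tfrac12(f+f_h)-\bar f\right|\le C_2\beta\left(|\nabla u|^2+\beta^2u^2|\nabla\rho|^2\right),
\]
with $C_2$ depending only on $\beta\rho_*$. Using \eqref{eq:kato} with $\xi=u$, and $\beta\le\delta$, we arrive at
\[
\frac\delta4\int|\nabla u|^2\le Ch^2+C_3\beta\int|\nabla u|^2,
\]
where $C_3$ also depends only on $\beta\rho_*$. Take $\Lambda=\max\{1,8C_3\}$. Then $\|\nabla u\|_2\le C|h|$. Hence $v$ is bounded in $H^2(B_{1/2}(z))$ and $\nabla\rho$ in $L^6(B_{1/2}(z))$, uniformly in $z$. By H\"older's and Sobolev's inequalities, for every $\eta>0$,
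\begin{equation}\label{eq:form}
\int|\nabla\rho|^2\rho_Y\le\eta\int\tau_Y+C_\eta\Tr Y .
\end{equation}

(iii) Comparison with $\gamma-tY$, $t\downarrow0$, gives
\[
\int\left[m\tau_Y+(\beta\tau+W'(\rho)+\Phi+\vep\langle x\rangle)\rho_Y+2\delta\nabla\rho\cdot\nabla\rho_Y\right]\le0 .
\]
Together with \eqref{eq:loc} and \eqref{eq:form}, this implies \eqref{eq:tY}. \epf

\subsection{Stability of nuclear matter}\label{s:stab}
Assume (A1). Define the excess energy and its density by
\[
\cX(\gamma)=\cE_0(\gamma)-\mu\Tr\gamma=\int\fe,\qquad \fe=m\tau+W(\rho)-\mu\rho+\delta|\nabla\rho|^2 .
\]
Let $\delta_c$ be the infimum of those $\delta>0$ for which $\cX\ge0$ on all finite admissible states. Put $\tau_0=c_q\rho_0^{5/3}$ and, with a constant $\tau_*\ge\tau_0$ fixed below,
\[
\fd=\rho(\rho-\rho_0)^2+|\nabla\rho|^2+(\tau-\tau_*)_+ .
\]
By the coarea formula, for an admissible state and an open set $U$ there is $t\in(\rho_0/3,2\rho_0/3)$ such that $S=\{\rho>t\}$ satisfies
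\begin{equation}\label{eq:S}
\Per(S;U)\le C\int_U\fd,\qquad |\rho-\rho_0|^2\le C\fd\ \text{ on }S,\qquad \rho\le C\fd\ \text{ off }S .
\end{equation}
For standard facts on sets of finite perimeter we refer to \cite{Mag}.

\begin{lemma}\label{lem:coer}
(i) There is $\delta_0<\infty$, independent of $\delta$, such that $\delta_c\le\delta_0$ and, for every admissible state, $\fe^+=\fe+\delta_0\fd$ satisfies
\begin{equation}\label{eq:pos}
\int\chi^2\fe^+\ge-C\int|\nabla\chi|^2 .
\end{equation}
Here $\chi$ is Lipschitz with compact support or, for finite states, constant outside a compact set.

(ii) If $\delta>\delta_c$, $\gamma$ is finite and admissible, $M=\Tr\gamma$ and $0\le B\le\gamma$, then
\begin{equation}\label{eq:coer}
\int\fd\le C\cX(\gamma),\quad \int\tau_B\le C(\Tr B+\cX(\gamma)),\quad \cX(\gamma)\ge c\min\{M,M^{2/3}\}.
\end{equation}
\end{lemma}
\pf We localize in the values of $\rho$, as in \cite{SS}. Let $P_k=q(2\pi)^{-3}\int(k^2-|p|^2)_+dp$. The line $k^2r-P_k$ is tangent to $c_qr^{5/3}$ at $r=qk^3/(6\pi^2)$. From $w\gamma w\le w^2$ we get
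\begin{equation}\label{eq:ber}
\int\tau_{w\gamma w}\ge\int w^2(k^2\rho-P_k)+\Tr(-\Delta-k^2)_+w\gamma w .
\end{equation}
Each point of $[0,\rho_*]$ has a neighborhood on which
\[
(1+\beta r)(k^2r-P_k)+W(r)-\mu r\ge c\,r(r-\rho_0)^2,
\]
where $k$ corresponds to the tangent at that point. At $0$ and $\rho_0$ this follows from (A1), and elsewhere from $e(r)>\mu r$. Choose a finite cover, with numbers $k_j$ and a subordinate smooth partition $\sum\theta_j^2=1$, such that $k_0=0$, $\theta_0=1$ near $0$, and $k_1=k_F$, $\theta_1=1$ near $\rho_0$. Put $f_j=\sqrt m\,\theta_j(\rho)$ and $w_j=\chi f_j$. By \eqref{eq:loc},
\[
\sum_j\tau_{w_j\gamma w_j}\le\chi^2m\tau+(\delta_0-1)\chi^2|\nabla\rho|^2+C|\nabla\chi|^2
\]
for some $\delta_0$. Summing \eqref{eq:ber}, we obtain
\begin{align}
\int\chi^2(\fe+\delta_0|\nabla\rho|^2)+C\int|\nabla\chi|^2\ge{}&\sum_j\Tr(-\Delta-k_j^2)_+w_j\gamma w_j\nonumber\\
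&+c\int\chi^2\left[\rho(\rho-\rho_0)^2+|\nabla\rho|^2\right].\label{eq:sum}
\end{align}
This holds for all $\delta\ge0$ and proves (i).

For $\delta>\delta_c$ we have $\cX\ge(\delta-\delta_c)\|\nabla\rho\|_2^2$. So for $\chi=1$ the right side of \eqref{eq:sum} is at most $C\cX$. In particular,
\begin{equation}\label{eq:Tj}
\Tr(-\Delta-k_j^2)_+f_j\gamma f_j\le C\cX(\gamma).
\end{equation}
The pointwise bound $\tau_B\le2\sum_j\tau_{f_jBf_j}+C|\nabla\rho|^2$ now gives the second inequality in \eqref{eq:coer}. For $B=\gamma$, split each $f_j\phi_i$ into momenta below and above $2\max_jk_j$. Since $f_j\gamma f_j\le C$, the low momenta contribute a bounded function, which fixes $\tau_*$. By \eqref{eq:Tj}, the high momenta contribute a function with integral at most $C\cX$. This proves the first inequality. Finally, \eqref{eq:S} and the isoperimetric inequality give $M\le C\cX+C|S|\le C\cX+C\cX^{3/2}$. \epf

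\section{Limiting behavior for large nucleon number}
From now on (A1) and (A2) hold. Let $\Pi$ be the projection onto momenta $|p|\le k_F$. For $A\subset\R^3$ put $\gamma[A]=w\Pi w$, where $w$ is the convolution of $1_A$ with a fixed radial mollifier supported in the unit ball. This state is admissible, with $\rho=\rho_0w^2$ and $\tau=\tau_0w^2+\rho_0|\nabla w|^2\ge c_q\rho^{5/3}$. Therefore
\begin{equation}\label{eq:ref}
\fe\ge0,\qquad \int(\fe+\fd)\le C\int\left[w(1-w)+|\nabla w|^2\right]\le C\Per(A).
\end{equation}
Taking balls for $A$, and using \eqref{eq:coer}, we find for $M\le N$ that
\begin{equation}\label{eq:s}
c\min\{M,M^{2/3}\}\le s(M):=I(M)-\mu M\le CM^{2/3}.
\end{equation}

\subsection{Surface tension}
Let $Q_r=(-r/2,r/2)^3$ and $H=\{x_3<0\}$. Let $\fe_H$ be the excess density of $\gamma[H]$, and $\sigma_0=\int_\R\fe_H\,dx_3$. We define
\begin{equation}\label{eq:sigma}
\sigma=\sigma_0+\inf\frac1{L^2}\int_{Q_L}(\fe_{\tilde\gamma}-\fe_H),\qquad
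\tilde\gamma=\chi\gamma'\chi+\chi'\gamma[H]\chi' .
\end{equation}
The infimum runs over $L>0$, admissible states $\gamma'$, and Lipschitz pairs with $\chi^2+\chi'^2=1$ and $\chi=0$ outside $Q_L$.

Let $R=R_n\to\infty$; we usually omit the index $n$. We say that admissible states $\gamma_n$ \emph{converge to} $(\Omega,\nu,\varpi)$ in an open set $U$ if
\[
\rho(R\,\cdot)\to\rho_01_\Omega\ \text{ in }L^1_{\rm loc}(U),\qquad
R\,\fe(R\,\cdot)\to\nu,\quad R\,\fd(R\,\cdot)\to\varpi\ \text{ in }\mathcal D'(U).
\]
A subsequence converges in a bounded set $U$ whenever
\begin{equation}\label{eq:comp}
\int\psi^2(x/R)\,\fe^+\,dx+\int_{RU}\fd\le CR^2
\end{equation}
for some $\psi\in C_c^\infty$ equal to $1$ on $U$. For the density this follows from \eqref{eq:S}, which also gives $\Per(\Omega;U)\le C$. For $\fe^+$, apply \eqref{eq:pos} to the rescaled functions $\psi\sqrt{1\pm\varphi}$, with $\varphi\in C_c^\infty(U)$ and $|\varphi|\le\frac12$. This bounds $R\,\fe^+(R\,\cdot)$ in the dual of $C_c^1(U)$. Using $\psi\sqrt{\varphi+\eta}$ with $\varphi\ge0$ and $\eta\downarrow0$ shows that $\nu+\delta_0\varpi\ge0$. Thus $\nu$ is a signed Radon measure. We call a set \emph{null} if it is null for $|\nu|+\varpi$.

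\begin{lemma}\label{lem:glue}
Let $\gamma_n$ and $\gamma_n'$ converge to $(\Omega,\nu,\varpi)$ and $(\Omega',\nu',\varpi')$ near the closure of a cube $Q$. Assume that $\partial Q$ is null for both limits and that $\Omega=\Omega'$ near $\partial Q$. Then there are Lipschitz pairs with $\chi^2+\chi'^2=1$, $\chi=0$ outside $RQ$ and $\chi(R\,\cdot)\to1_Q$ a.e., such that $\tilde\gamma=\chi\gamma'\chi+\chi'\gamma\chi'$ satisfies
\[
R^{-2}\int(\tilde\fe-\fe)\to\nu'(Q)-\nu(Q).
\]
\end{lemma}
\pf Take a concentric cube $Q'\Subset Q$ with $\Omega=\Omega'$ on $Q\setminus Q'$. Then
\[
\vep:=R^{-1}+R^{-3}\int_{R(Q\setminus Q')}(|\rho-\rho'|+\fd+\fd')\to0 .
\]
Divide $R(Q\setminus Q')$ into concentric layers of thickness $\ell=\vep^{-1/2}\le R^{1/2}$. On one of them the integral is at most $C\vep\ell R^2$. Let $\vartheta$ increase linearly from $0$ to $\pi/2$ across this layer, and put $\chi=\cos\vartheta$, $\chi'=\sin\vartheta$. The function $\tilde\fe-\chi^2\fe'-\chi'^2\fe$ vanishes off the layer. On the layer, by \eqref{eq:loc} and $\tau\le\tau_*+\fd$, its modulus is at most $C(\ell^{-2}+|\rho-\rho'|+\fd+\fd')$. Hence
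\[
\int(\tilde\fe-\fe)=\int\chi^2(\fe'-\fe)+O(R^2\sqrt\vep).
\]
Let $\psi_1,\psi_2$ be rescaled smooth cutoffs, with $0\le\psi_1<1$ supported in $RQ'$ and $\psi_2=1$ on $RQ$. Then $\chi^2-\psi_1^2=\chi^2(1-\psi_1^2)$ and $\psi_2^2-\chi^2=(\psi_2\chi')^2$ are squares of functions with Dirichlet integrals $O(R+R^2/\ell)$. By \eqref{eq:pos}, the limit points of $R^{-2}\int\chi^2\fe^+$ lie between the values of $\nu+\delta_0\varpi$ on $Q'$ and on $\overline Q$. The analogous statements hold for $\fd$ and for $\gamma'$. A diagonal choice with $Q'\uparrow Q$ finishes the proof. \epf

The next result is an analogue for density matrices of Modica's theorem \cite{Mod}. Its second part uses the blow-up method of \cite{FM}.

\begin{theorem}\label{thm:gamma}(Sharp interface limit) We have $\sigma>0$, and the following hold.

(i) For every bounded set $\Omega$ of finite perimeter there are finite admissible states, supported in $B_{CR}$, with $\rho(R\,\cdot)\to\rho_01_\Omega$ in $L^1$ and $\limsup R^{-2}\cX\le\sigma\Per(\Omega)$.

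(ii) Every limit $(\Omega,\nu,\varpi)$ in $U$ satisfies $\nu\ge\sigma\Per(\Omega;\cdot)$. In particular, equality holds for limits of the states in (i).
\end{theorem}
\pf (i) Let $\Omega$ first be a polyhedron. Fix a competitor in \eqref{eq:sigma}, with side $L$ and value $\sigma'$. Cover the faces of $R\Omega$, up to area $O(R)$, by disjoint cubes of side $L$ which are centered on the faces, parallel to them and away from the edges. In each cube $\gamma[R\Omega]$ has the densities of a rigidly moved $\gamma[H]$, and we insert the correspondingly moved competitor. By \eqref{eq:loc}, each insertion changes $\cX$ by $(\sigma'-\sigma_0)L^2$. Thus $\cX=\sigma'R^2\Per(\Omega)+O(R)$. The last bound in \eqref{eq:coer} gives $\sigma'\ge c$, so $\sigma>0$. Polyhedral approximation and a diagonal argument with $\sigma'\to\sigma$ prove (i).

(ii) Firstly, we show that $\nu\ge-C\Per(\Omega;\cdot)$. Let $\hat Q\Subset U$ be an open cube, and let $A$ be the one of $\hat Q\cap\Omega$ and $\hat Q\setminus\Omega$ with smaller volume. The Poincar\'e and trace inequalities give $\Per(A)\le C\Per(\Omega;\hat Q)$. Stack $k^3$ translates of $\hat Q$ to form a cube, and let $\Omega''$ be the union of the corresponding translates of $\hat Q\cap\Omega$. In both cases
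\[
\Per(\Omega'')\le k^2\Per(\hat Q)+k^3\Per(A).
\]
Along a subsequence $\gamma[R\Omega'']$ converges, with nonnegative limiting excess by \eqref{eq:ref}. For all but countably many concentric cubes $Q\Subset\hat Q$, Lemma \ref{lem:glue} lets us insert a translate of $\gamma_n$ in each of the $k^3$ translates of $RQ$. The resulting state has $\cX\ge0$, whence $0\le C\Per(\Omega'')+k^3\nu(Q)$. Letting $Q\uparrow\hat Q$ and then $k\to\infty$ gives $\nu(\hat Q)\ge-C\Per(\Omega;\hat Q)$, and the claim follows.

Secondly, it remains to bound the density $\theta$ of $\nu$ with respect to $\Per(\Omega;\cdot)$. At almost every point for this measure, the blow-ups of $(\Omega,\nu,\varpi)$ converge, after a rotation, to $(H,\theta\Per(H;\cdot),\theta'\Per(H;\cdot))$ with $\theta'<\infty$. A diagonal sequence of rigidly moved states $\gamma_n$ then converges to this triple in $Q_2$, at scales still tending to infinity. Apply Lemma \ref{lem:glue} in $Q_1$, with these states inside and $\gamma[H]$ outside. By \eqref{eq:sigma}, $\sigma-\sigma_0\le\theta-\sigma_0$. \epf

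\subsection{The mass formula}
For $g\ge0$ consider the liquid drop problem
\[
\cL_g(\Omega)=\sigma\Per(\Omega)+g\rho_0^2D(1_\Omega),\qquad L_g(t)=\inf\{\cL_g(\Omega):\rho_0|\Omega|=t\}.
\]
The function $L_g$ is continuous and subadditive, with $L_g(0)=0$. We use the theorem of \cite{CG}: \emph{among sets in $\R^3$ of volume $V$, the minimizers of $\Per(\Omega)+D(1_\Omega)$ are exactly the balls if $V\le V_*$, and there is no minimizer if $V>V_*$.}

By scaling, $L_g(1)$ corresponds to $V=g\rho_0/\sigma$. So it has no minimizer for $g>g_*$. For $g\le g_*$ and $t\le1$ we have $L_g(t)=c_1t^{2/3}+c_2gt^{5/3}$, with the coefficients displayed in \eqref{eq:BW}. For $0<t<1$, the quantity $L_g(t)+L_g(1-t)-L_g(1)$ is then strictly decreasing in $g\in[0,g_*]$ and nonnegative at $g_*$. Hence it is positive for $g<g_*$.

\begin{theorem}\label{thm:mass}(Liquid drop limit)
Let $N\to\infty$, $\kappa N\to g\in[0,\infty)$ and $R=N^{1/3}$. Then
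\[
E(N)=\mu N+L_g(1)N^{2/3}+o(N^{2/3}).
\]
In particular \eqref{eq:BW} holds. Let $\gamma$ be admissible states with $\Tr\gamma\le N$ and $\cE(\gamma)\le E(N)+o(N^{2/3})$. Along a subsequence there are points $z_j$, depending on $N$, and at most countably many sets $\Omega_j$ of positive volume such that
\begin{equation}\label{eq:dec}
|z_i-z_j|\to\infty\ (i\ne j),\quad \rho(R(z_j+\cdot))\to\rho_01_{\Omega_j}\text{ in }L^1_{\rm loc},\quad \rho_0\sum_j|\Omega_j|=1 .
\end{equation}
If $g<g_*$, there is only one set and it is a ball. If $g>g_*$, there are at least two.
\end{theorem}
\pf By Theorem \ref{thm:gap} we may replace $E$ by $I$. Take a bounded, almost optimal set for $L_g(1-\eta)$ and apply Theorem \ref{thm:gamma}(i). The Coulomb energy of these states, divided by $R^2$, converges to $g\rho_0^2D(1_\Omega)$. The missing mass costs at most $C(\eta N)^{2/3}$, by subadditivity and \eqref{eq:s}. Thus $\limsup R^{-2}s(N)\le L_g(1)$.

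For $\gamma$ as in the statement, $\cX(\gamma)+|\mu|(N-\Tr\gamma)\le CR^2$. By \eqref{eq:S} and \eqref{eq:coer}, the set $S'=S/R$ has bounded perimeter, $\|\rho(R\,\cdot)-\rho_01_{S'}\|_1\to0$ and $\rho_0|S'|\to1$. Order the unit lattice cubes $Q$ by decreasing $|S'\cap Q|$. The relative isoperimetric inequality gives $\sum|S'\cap Q|^{2/3}\le C$. So the volume of $S'$ outside the first $k$ cubes is at most $Ck^{-1/3}$. Passing to a subsequence and grouping cubes at bounded mutual distance yields \eqref{eq:dec}.

Fix $J$ and $A\ge1$. For $j\le J$ choose $r_j\in[A,2A]$ such that the layer $\{r_jR<|x-Rz_j|<r_jR+1\}$ has mass at most $CR^2/A$. We may assume that $r_j$ converges, and we keep the same name for the limit. Cut along these layers by Lemma \ref{lem:cut}. All pieces have $\cX\ge0$, hence also $\cX\le CR^2$. Theorem \ref{thm:gamma}(ii), applied to the $J$ inner pieces, gives
\[
\liminf R^{-2}(\cE(\gamma)-\mu N)\ge\sum_{j\le J}\cL_g(\Omega_j\cap B_{r_j})-CJ/A .
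\]
Letting $A\to\infty$ and then $J\to\infty$, we get
\[
L_g(1)\ge\liminf R^{-2}s(N)\ge\sum_j\cL_g(\Omega_j)\ge\sum_jL_g(\rho_0|\Omega_j|)\ge L_g(1).
\]
Equality holds throughout. The remaining assertions follow from the properties of $L_g$ above. \epf

\begin{remark}
If $\delta<\delta_c$, distant copies of a state with $\cX<0$ give $I(N)\le(\mu-c)N$ for large $N$. So $\delta_c$ cannot be replaced by a smaller number in (A2).
\end{remark}

\subsection{Absorption of a small cluster}
By \eqref{eq:s}, a separate cluster of mass $K\ge1$ costs at least $cK^{2/3}$. A much larger nucleus takes up this mass at a smaller cost, however slowly $K$ grows.

\begin{theorem}\label{thm:add}(Absorption)
If $\kappa N$ is bounded, $K\to\infty$ and $K/N\to0$, then
\[
s(N)\le s(N-K)+o(K^{2/3}).
\]
\end{theorem}
\pf It suffices to argue along subsequences. Fix a small $v>0$ and define $R$ by $K=\rho_0vR^3$, so that $R=o(N^{1/3})$. The constants below do not depend on $v$. Let $\gamma$ be admissible with $\Tr\gamma\le N-K$ and $\cE(\gamma)\le I(N-K)+1$. The set $S$ in \eqref{eq:S} has $|S|\ge cN$ and $\Per(S)\le CN^{2/3}$.

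Firstly, we find a piece of surface with controlled energy. Call a lattice cube of side $R/8$ full if $S$ occupies at least half of it. The other cubes contain at most $CR\Per(S)=o(N)$ of the volume of $S$, so at least $cN/R^3$ cubes are full. By the isoperimetric inequality in $\mathbb Z^3$, at least $cN^{2/3}/R^2$ of them have a neighbor which is not full. Among their centers choose $J\ge cN^{2/3}/R^2$ points $x_j$ such that the cubes $x_j+RQ_3$ are disjoint. Both $S$ and its complement have volume at least $cR^3$ in each $x_j+RQ_{1/2}$.

Let $\psi\in C_c^\infty(Q_3)$ equal $1$ on $Q_2$, with $\sqrt{1-\psi^2}$ smooth, and put $\psi_j=\psi((\cdot-x_j)/R)$. Applying \eqref{eq:pos} to $(1-\sum\psi_j^2)^{1/2}$ and using \eqref{eq:coer}, we get
\[
\sum_j\Big(\int\psi_j^2\fe^++\int_{x_j+RQ_2}\fd\Big)\le CN^{2/3}+CJR\le CJR^2 .
\]
So \eqref{eq:comp} holds around one $x_j$, which we move to the origin. Along a subsequence $\gamma$ converges in $Q_2$ to some $(\Omega,\nu,\varpi)$ with
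\[
\Per(\Omega;Q_2)\le C,\qquad \min\{|Q_{1/2}\cap\Omega|,|Q_{1/2}\setminus\Omega|\}\ge c .
\]

Secondly, we push this surface outwards. The subsets of $Q_2$ with these two properties form a compact family in $L^1$. Hence there is a finite family of fields $X\in C_c^\infty(Q_{1/2};\R^3)$, independent of $v$, one of which has $\int_\Omega\operatorname{div}X>1$. Flowing along it for a time $O(v)$ gives a set $\Omega'\subset Q_2$, equal to $\Omega$ outside $Q_{1/2}$, with
\[
|\Omega'|=|\Omega|+v-v^2,\qquad \Per(\Omega';Q_{1/2})\le\Per(\Omega;Q_{1/2})+Cv .
\]
Let $\gamma'$ be given by Theorem \ref{thm:gamma}(i) for $\Omega'$, and pass to a convergent subsequence. Insert $\gamma'$ into $\gamma$ by Lemma \ref{lem:glue}, in a cube $Q_r$, $\frac12<r<1$, whose boundary is null for both limits. By Theorem \ref{thm:gamma}(ii), $\cX$ increases by at most $(Cv+o(1))R^2$. By \eqref{eq:easy}, the Coulomb energy changes by $O(N^{-1/3}R^3)=o(R^2)$. The trace increases by $K'=(1-v+o(1))K$. Subadditivity and \eqref{eq:s} now give, for large $N$,
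\[
s(N)\le s(N-K+K')+s(K-K')\le s(N-K)+C(v^{1/3}+v^{2/3})K^{2/3}.
\]
Since $v$ is arbitrary, the theorem follows. \epf

\section{Existence and non-existence of ground states}
We can now state the main result.

\begin{theorem}\label{thm:main}(Sharp threshold)
Assume (A1) and (A2), and let $g_*$ be given by \eqref{eq:gstar} and \eqref{eq:sigma}. For every $\eta>0$ there is $N_0$ such that the following hold for all $N\ge N_0$.

(i) If $0\le\kappa N\le g_*-\eta$, then a ground state exists. All minimizing sequences are relatively compact in $L^2$ up to translations, and
\[
E(N)<E(N-K)+E(K),\qquad K=1,\dots,N-1 .
\]

(ii) If $\kappa N\ge g_*+\eta$, then there is no ground state.

In particular, the largest $N$ with a ground state is $(g_*+o(1))/\kappa$ as $\kappa\to0^+$.
\end{theorem}

\subsection{Non-existence}
\noindent{\it Proof of Theorem \ref{thm:main}(ii)}. We average over cutting planes, as in \cite{FKN,FNV}. Let $\gamma$ be a ground state, $\omega\in\mathbb S^2$ and $t\in\R$. Use Lemma \ref{lem:cut} with $\vartheta$ increasing linearly across the slab $\Sigma_t=\{t<\omega\cdot x<t+1\}$. For $h>1$ the orbitals $\chi\phi_i+(\chi'\phi_i)(\cdot-h\omega)$ are orthonormal. Letting $h\to\infty$ shows that $E(N)\le\cE(\chi\gamma\chi)+\cE(\chi'\gamma\chi')$, and so
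\begin{equation}\label{eq:plane}
\kappa\iint\frac{(\chi^2\rho)(x)(\chi'^2\rho)(y)}{|x-y|}\,dx\,dy\le C\int_{\Sigma_t}\rho .
\end{equation}
We have $\int[\chi^2(x)\chi'^2(y)+\chi^2(y)\chi'^2(x)]\,dt\ge|\omega\cdot(x-y)|$. Integrating \eqref{eq:plane} over $t$ and $\omega$ therefore gives $\kappa N\le C$, with $C$ depending only on the nuclear parameters. This bound uses neither (A1) nor (A2).

If (ii) fails, there are thus ground states with $N\to\infty$ and $\kappa N\to g\in(g_*,\infty)$. By Theorem \ref{thm:mass}, \eqref{eq:dec} holds with at least two sets. Given $\vep>0$, choose $J$ and $A$ so that, for large $N$, the balls $B_{AR}(Rz_j)$, $j\le J$, contain all but $\vep N$ of the mass. We may require that the first two contain at least $cN$ each, with $c$ independent of $\vep$. Let $\omega$ point from $z_1$ to $z_2$ and put $\ell=R|z_1-z_2|$, so that $\ell/R\to\infty$. The set of $t$ for which $\Sigma_t$ separates these two balls and meets none of the $J$ balls has measure at least $\ell/2$. For such $t$, the left side of \eqref{eq:plane} is at least $\kappa c^2N^2/(2\ell)$. Integrating over these $t$ gives $\kappa c^2N^2/4\le C\vep N$, which is false for small $\vep$. \epf

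\subsection{Existence}
Theorem \ref{thm:add} will exclude the loss of a large mass. For a bounded loss, we refill the depleted orbitals with waves just above the Fermi surface.

\begin{lemma}\label{lem:fill}
Fix positive integers $J,K_0$, and let $N\to\infty$ with $\kappa N$ bounded. Let $\gamma=\sum_{i\le N}|\phi_i\rangle\langle\phi_i|$ be admissible, with orthogonal $\phi_i$, and put $d_i=1-\|\phi_i\|^2$. If $\sum_id_i\le K_0$ and $\cX(\gamma)\le CN^{2/3}$, then
\[
E(N)\le\cE(\gamma)+(\mu+o(1))\,d,\qquad d=d_1+\dots+d_J .
\]
\end{lemma}
\pf The first variation of $\cE$ at $\gamma$ is the quadratic form
\[
\langle v,\mathcal Hv\rangle=\int\left[m|\nabla v|^2+(\beta\tau+W'(\rho)+\Phi)|v|^2+2\delta\nabla\rho\cdot\nabla|v|^2\right].
\]
Let $f=f_1$ be the function in \eqref{eq:Tj} and $m_0=1+\beta\rho_0$. By \eqref{eq:S} and \eqref{eq:coer}, $\|\rho-\rho_01_S\|_1=o(N)$. Hence $\|f\|_2^2=m_0N/\rho_0+o(N)$, $\|\nabla f\|_2^2=o(N)$, $\int f^2|\rho-\rho_0|=o(N)$, and
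\begin{equation}\label{eq:ft}
\int f^2\tau\le\int m\tau\le\cX(\gamma)+\mu\Tr\gamma-\int W(\rho)=(\tau_0+o(1))\|f\|_2^2 .
\end{equation}
By \eqref{eq:coer}, the weight $h=\fd+\sum_{i\le J}|\nabla\phi_i|^2$ has integral $O(N^{2/3})$.

Fix $\eta>0$ and a unit vector $\mathbf e\in\mathbb C^q$. Choose $J+2K_0$ independent momenta $p_j$, uniformly distributed in $A=\{k_F+\eta\le|p|\le k_F+2\eta\}$. Put
\[
y_j=\|f\|_2^{-1}fe^{ip_j\cdot x}\mathbf e,\qquad \zeta_j=Py_j,\qquad P=1_{(1/2,1]}(\gamma)\le2\gamma .
\]
For small $c$, the operator $B=c\,Pf1_A(-i\nabla)fP$ satisfies $0\le B\le\gamma$. By \eqref{eq:Tj}, $\Tr B\le C_\eta N^{2/3}$. Since $\EE|\zeta_j\rangle\langle\zeta_j|\le C_\eta B/N$, \eqref{eq:coer} and $\rho_B\le\rho_*$ yield
\[
\EE\Big(\|\zeta_j\|_{H^1}^2+\int h|\zeta_j|^2\Big)\le C_\eta N^{-1/3}.
\]
Also $\|\zeta_j\|_\infty\le C\|\zeta_j\|_2$, because $\rho_P\le2\rho_*$. For $F=f^2$ and $F=f^2\min\{\tau,\tau_*\}$, Plancherel's theorem gives $\EE|\hat F(p_j-p_k)|^2\le C_\eta N$ when $j\ne k$. By Markov's inequality, we can fix the $p_j$ so that all these bounds hold without the expectation, with larger constants.

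The functions $y_j-\zeta_j$ are then orthonormal up to $o(1)$ and orthogonal to the range of $P$. Uniformly over unit vectors $v$ in their span,
\begin{equation}\label{eq:v}
\|v\|_\infty\to0,\quad \int h|v|^2\to0,\quad \|\nabla v\|_2\le C,\quad \int|\phi_i|^2|\nabla v|^2\to0\quad(i\le J).
\end{equation}
The last limit holds because $\nabla v$ is the sum of a function small in $L^\infty$ and a function small in $L^2$. The bounds on $\hat F$ remove the cross terms in $\langle v,\mathcal Hv\rangle$. With \eqref{eq:easy}, \eqref{eq:ft} and \eqref{eq:v} we obtain
\[
\langle v,\mathcal Hv\rangle\le m_0(k_F+2\eta)^2+\beta\tau_0+W'(\rho_0)+o(1)\le\mu+C\eta+o(1),
\]
since $m_0k_F^2+\beta\tau_0+W'(\rho_0)=e'(\rho_0)=\mu$.

At most $2K_0$ eigenvalues of $\gamma$ lie in $(0,1/2]$. So the span contains orthonormal vectors $v_1,\dots,v_J$ orthogonal to all $\phi_i$. For $i\le J$ replace $\phi_i$ by $\phi_i\pm\sqrt{d_i}\,v_i$, with the sign chosen so that $\pm\operatorname{Re}\langle v_i,\mathcal H\phi_i\rangle\le0$. This gives a state of rank at most $N$. Denoting the changes of the densities by $\dot\rho,\dot\tau$, its energy is at most
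\[
\cE(\gamma)+\sum_{i\le J}d_i\langle v_i,\mathcal Hv_i\rangle+C\|\dot\rho\|_{H^1}^2+\beta\int|\dot\rho\,\dot\tau|+\kappa D(\dot\rho).
\]
By \eqref{eq:v}, $\|\dot\rho\|_1\le C\sqrt d$ and $\kappa\to0$, the last three terms are $o(1)\,d$. Since $\eta$ is arbitrary, the lemma follows. \epf

\noindent{\it Proof of Theorem \ref{thm:main}(i)}. Consider $N\to\infty$ with $\kappa N\to g<g_*$, and for each $N$ a minimizing sequence $(\phi_i^k)_{i\le N}$, $k\to\infty$. It suffices to show that, for some of these $N$, a translated subsequence converges in $L^2$. Indeed, this rules out a sequence of counterexamples to compactness. Compactness gives a ground state by lower semicontinuity. It also gives strict binding, since equality would produce a minimizing sequence with two receding parts. We truncate the orbitals to get admissible states $\gamma_k$. If these converge to a limit of trace $N$, the mass removed by truncation tends to zero and the original orbitals converge too.

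Firstly, we split off the main cluster. By Theorem \ref{thm:mass}, every admissible state of trace at most $N$ and energy at most $E(N)+1$ has mass $N-o(N)$ in some ball of radius $CN^{1/3}$. We center these balls at the origin and take a weak $H^1$ limit $(\phi_i)$ as $k\to\infty$. After a unitary change of the index $i$, the $\phi_i$ are orthogonal and $d_i=1-\|\phi_i\|^2$ is nonincreasing. Call the limit state $\gamma$. Then
\[
K:=\sum_id_i=N-\Tr\gamma=o(N).
\]
Apply Lemma \ref{lem:cut} across spherical layers whose radii tend to infinity so slowly that $\chi_k\phi_i^k\to\phi_i$ in $L^2$ and the mass in the layers tends to zero. Put $\gamma_k'=\chi_k'\gamma_k\chi_k'$. Along a subsequence $E'=\lim\cE_0(\gamma_k')$ exists, and
\begin{equation}\label{eq:split}
E(N)\ge\cE(\gamma)+E' .
\end{equation}
The Gram matrices of $(\chi_k\phi_i^k)$ and $(\chi_k'\phi_i^k)$ add up to at most the identity. So the $i$-th largest eigenvalue of $\gamma_k'$ is at most $d_i+o(1)$ as $k\to\infty$.

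Secondly, $K$ is bounded. From \eqref{eq:coer} we get $E'\ge\mu K+c\min\{K,K^{2/3}\}$. With \eqref{eq:split} and Theorem \ref{thm:gap}, this gives $\cX(\gamma)\le CN^{2/3}$ and
\[
s(N)+C\ge s(N-K)+c\min\{K,K^{2/3}\}.
\]
By Theorem \ref{thm:add}, $K\le K_0$ for an integer $K_0$ independent of $N$.

Thirdly, we claim that there are $J$ and $c_0>0$, independent of $N$, such that
\begin{equation}\label{eq:rest}
E'\ge(\mu+c_0)\,d,\qquad d=d_1+\dots+d_J .
\end{equation}
By \eqref{eq:coer} we can choose $0<c_0<|\mu|/2$ so that $\cE_0(\gamma'')\ge(\mu+2c_0)\Tr\gamma''$ for admissible states $\gamma''$ of trace at most $K_0+1$. We may assume $E'<0$. For large $k$, the densities $\rho',\tau'$ of $\gamma'=\gamma_k'$ then satisfy
\[
\int\tau'\le C\int\rho'^{\,5/3}\le C\|\gamma'\|^{2/3}\int\tau' .
\]
Here we used the Lieb--Thirring inequality $\int\rho_B^{5/3}\le C\|B\|^{2/3}\int\tau_B$ for $B\ge0$ \cite{LT}. Thus $\int\tau'\le C(K_0+1)$ and $d\ge d_1\ge c$.

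Fix $\eta>0$. The part of $\gamma'$ beyond its $J$ largest eigenvalues has norm at most $(K_0+1)/J$. By the same inequality, its density is small in $L^{5/3}$ when $J$ is large. The set $\{\rho'>\eta^2\}$ has measure at most $(K_0+1)/\eta^2$. So for $J=J(\eta,K_0)$, this part has mass at most $\eta$ there. Consequently $\gamma''=w\gamma'w$, with $w=(1-\eta/\sqrt{\rho'})_+$, has trace at most $d+\eta+o(1)$. Multiplication by $w$ is a $1$-Lipschitz map of the vector of orbitals, and it does not increase $\rho'$, $\tau'$ or $|\nabla\rho'|$. Hence $\cE_0(\gamma'')\le\cE_0(\gamma')+C\eta$, and
\[
E'\ge(\mu+2c_0)(d+\eta)-C\eta .
\]
Since $d\ge c$, a small $\eta$ gives \eqref{eq:rest}.

Lastly, \eqref{eq:split}, \eqref{eq:rest} and Lemma \ref{lem:fill} give $(\mu+c_0)d\le(\mu+o(1))d$. For large $N$ this forces $d=0$, and hence $K=0$. The limit has trace $N$ and the convergence is strong in $L^2$. \epf

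\section{Conclusion}
Under (A1) and (A2), we determined for which large $N$ the Skyrme--Hartree--Fock energy \eqref{eq:en} has a ground state, up to a window of relative width $o(1)$ around $N=g_*/\kappa$. Below the threshold, the rescaled ground state densities converge to a uniform ball and the energy obeys the Bethe--Weizs\"acker formula. The theorem of \cite{CG} enters only through the properties of the limiting liquid drop problem.

Several questions remain open. We proved that (A2) holds for all sufficiently large $\delta$, but we have not checked it for the parameter sets fitted to experiment. The number $N_0$ comes from compactness arguments, so the results say nothing about light nuclei. The case $F_0\le0$, unequal proton and neutron densities, and the spin-orbit interaction are not covered.

\end{document}
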